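\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs,hyperref}
\DeclareMathOperator{\Ac}{Ac}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\res}{res}
\newcommand{\A}{\mathscr{A}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TR}[1]{\textup{(TR4)}$_{#1}$}
\newcommand{\df}[1]{\langle\!\langle #1\rangle\!\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
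\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Defect operations and a strict hierarchy of octahedral axioms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Díaz Cabrera and Muro characterized the octahedral axiom by the vanishing of a secondary cohomology operation. We extend their operation to chains of any length $n$ and prove that, in an arbitrary pretriangulated category, its vanishing is equivalent to an axiom \TR{n}. The case $n=2$ is the octahedral axiom, and the case $n=3$ is the stronger form considered by Beilinson, Bernstein and Deligne. We then show that, over every field, each of these axioms is strictly stronger than the previous one. In particular, there are triangulated categories in which some composable pair has no good octahedron. As applications, we obtain bounded t-structures without a realization functor, bounded weight structures without a strong weight complex functor, and non-algebraic triangulated categories with a tilting object.
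\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A category satisfying Verdier's axioms (TR1)--(TR3) is called \emph{pretriangulated}. It was shown only recently that the octahedral axiom (TR4) does not follow from these; see \cite{Chen}. Two descriptions of the missing condition followed. He and Le \cite{HL} expressed it through local obstruction classes and through a lifting property. Díaz Cabrera and Muro \cite{DM} started from the natural isomorphism $\delta\colon\Sigma\Rightarrow[3]$ that Heller \cite{Heller} associates with a pretriangulation, regarded on the homotopy category of acyclic complexes. They attached to it a secondary operation, the \emph{naturality defect product} $\langle-,-\rangle_\delta$, and proved that, if idempotents split, (TR4) holds exactly when this operation vanishes.

The triangulated categories met in practice satisfy more than (TR4). Beilinson, Bernstein and Deligne \cite[Remarque 1.1.13]{BBD} observed that an octahedron gives rise to two further triangles, and that in the usual examples it can be chosen so that these are distinguished too. Such an octahedron is called \emph{good}. Whether every composable pair in a triangulated category has a good octahedron is recorded as an open problem in \cite[\S 2]{CO}.

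We place both conditions in one sequence. Following Neeman \cite{Nee91}, a morphism of distinguished triangles is \emph{good} if its mapping cone is distinguished. For $n\geq 1$, consider the following axiom.
\begin{itemize}
\item[\TR{n}] Let $T_1,\dots,T_n$ be distinguished triangles and, for each $i<n$, let a commutative square be given from the first morphism of $T_i$ to that of $T_{i+1}$. These squares extend to morphisms of triangles $\kappa_i\colon T_i\to T_{i+1}$ such that all the composites $\kappa_{j-1}\cdots\kappa_i$, $1\leq i<j\leq n$, are good.
\end{itemize}
Each axiom implies the previous one, \TR{1} is empty, and \TR{2} is equivalent to (TR4) by \cite[Thm.~1.8]{Nee91} and \cite[Prop.~1.4.6]{Nee01}. Unlike the higher triangulations of Künzer \cite{Kun} and Maltsiniotis \cite{Mal}, these axioms involve no additional structure.

We define an operation $\df{X}_\delta$ on chains $X=(X_1\to\dots\to X_n)$ of acyclic complexes, the \emph{$n$-fold defect}. For $n=2$ it carries the same information as the naturality defect product. Our first result extends the main theorem of \cite{DM} to every $n$ and removes its hypothesis on idempotents.

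\begin{theorem}[see Corollary \ref{chains} and Proposition \ref{bbd}]\label{thmA}
Let $\T$ be a pretriangulated category and $n\geq2$. The following are equivalent:
\begin{enumerate}
\item $\T$ satisfies \TR{n}.
\item All $n$-fold defects of $\delta$ vanish.
\end{enumerate}
For $n=3$, they hold if and only if every composable pair in $\T$ has a good octahedron.
\end{theorem}

Our main result says that none of these obstructions is redundant, and that all of them together still do not force an enhancement.

\begin{theorem}\label{thmB}
Let $\Bbbk$ be a field.
\begin{enumerate}
\item For every $m\geq2$ there are a finite-dimensional $\Bbbk$-algebra $A$ and a pretriangulation of $\D^b(\Mod A)$, with the usual shift, which restricts to $K^b(\proj A)$ and such that each of these two categories satisfies \TR{n} if and only if $n<m$.
\item If $\Bbbk$ is a prime field, there are a $\Bbbk$-algebra $A$ and a triangulation of $K^b(\proj A)$, with the usual shift, which satisfies \TR{n} for all $n$ and is not algebraic.
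\end{enumerate}
\end{theorem}

The case $m=2$ gives back the independence of (TR4). The case $m=3$ answers the question on good octahedra in the negative.

Non-algebraic triangulated categories have been constructed in \cite{MSS,RVdB,HL,Zhang}. Ours have the additional feature of living on a derived category. Recall that a realization functor for a t-structure exists in the presence of a filtered or algebraic enhancement \cite{BBD,KV}, and that Bondarko conjectured that every weight structure has a strong weight complex functor \cite[Conj.~3.3.3]{Bon}; see also \cite{Sch}.

\begin{corollary}[see Corollary \ref{hearts}]
Over every field there are triangulated categories with each of the following: a bounded t-structure with no realization functor; a bounded weight structure with no strong weight complex functor; a tilting object, but no algebraic enhancement.
\end{corollary}

As in \cite{Chen,HL}, the examples are obtained by multiplying $\delta$ by a central unit. What is new is the source of the unit. It comes from multiplication by $x^{m-1}$ on flags of $\Bbbk[x]/(x^{m+1})$-modules, which is stably zero on all flags of length $m-1$, but not on all flags of length $m$. The first fact is an instance of the theorem that the conductor of a curve singularity annihilates its stable category \cite{Wang,Ese}.

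Section \ref{sec:operation} introduces the operation. Section \ref{sec:heller} recalls Heller's theory. We prove Theorem \ref{thmA} in Section \ref{sec:axioms} and Theorem \ref{thmB} in Section \ref{sec:examples}. Section \ref{sec:hearts} contains the applications.

\section{The operation}\label{sec:operation}

\subsection{Definition}

Let $\A$ be an additive dg category closed under shifts and cones. The cone of a degree $0$ cocycle $a\colon U\to V$ comes with morphisms $\iota\colon V\to\Cone(a)$, $r\colon\Cone(a)\to V$, $s\colon U\to\Cone(a)$ and $\rho\colon\Cone(a)\to U$, of degrees $0,0,-1,1$, such that
\[\partial\iota=0,\quad\partial\rho=0,\quad\partial s=\iota a,\quad\partial r=-a\rho,\quad s\rho+\iota r=1.\]
Let $W$ be a dg $\A$-bimodule. It consists of complexes $W(U,V)$, and we write the actions of $\A$ as compositions. A \emph{natural class} in $W$ is a family $\theta_U\in H^0W(U,U)$ such that $\theta_Vf=f\theta_U$ for all $f\in H^*\A(U,V)$. For $W=\mathscr B(F-,G-)$, with $F,G\colon\A\to\mathscr B$ dg functors, this is a graded natural transformation $H^*(F)\Rightarrow H^*(G)$ of degree $0$.

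Let $Q$ be a finite quiver without oriented cycles. A \emph{$Q$-diagram} $X$ in $\A$ consists of objects $X_v$ and of a degree $0$ cocycle $a\colon X_v\to X_w$ for each arrow $a\colon v\to w$. Consider the families
\[d_v\in Z^0W(X_v,X_v),\qquad x_a\in W^{-1}(X_v,X_w),\qquad\partial x_a=d_wa-ad_v,\]
modulo those of the form $(\partial h_v,\ h_wa-ah_v+\partial y_a)$. We call their classes \emph{lifts}. They form a group $L(X,W)$.

A \emph{test} $p$ is a matrix of $\mathbb Z$-linear combinations of paths, that is, a morphism in the additive envelope of the $\mathbb Z$-linear path category of $Q$. It determines a cocycle $X(p)\colon U\to V$ between sums of the $X_v$, and we put $X_p=\Cone(X(p))$. A vertex $v$ is regarded as the test $0\to v$. Given a lift $\xi=[d,x]$, let $d_U,d_V$ be the diagonal matrices formed by the $d_v$, and define $x_p$ by linearity and the rule $x_{ba}=x_ba+bx_a$. Then $\partial x_p=d_VX(p)-X(p)d_U$, so we obtain a class
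\begin{equation}\label{xip}
\xi_p=[\,sd_U\rho+\iota d_Vr+\iota x_p\rho\,]\in H^0W(X_p,X_p).
\end{equation}

\begin{remark}\label{derived}
Let $\D(Q)$ be the derived category of $Q$-diagrams of dg $\A$-modules, and view $X$ in it through the Yoneda embedding. The standard two-term resolution for path categories gives
\[L(X,W)=\Hom_{\D(Q)}(X,X\otimes^{\mathbb L}_{\A}W),\]
and $\xi\mapsto\xi_p$ is the effect of the cone functor $(-)_p$. In the same way, morphisms $X\to X'$ in $\D(Q)$ are classes of families $(f_v,y_a)$ with $\partial y_a=f_wa-a'f_v$. They compose by $(f,y)(g,z)=(f_vg_v,\ f_wz_a+y_ag_v)$, and they are invertible when all $[f_v]$ are.
\end{remark}

\begin{definition}
Let $\PP$ be a set of tests containing the vertices. The \emph{defect} of a natural class $\theta$ at $X$ is
\[\df{X}^\PP_\theta=\big[(\theta_{X_p})_{p\in\PP}\big]\in\operatorname{coker}\Big(L(X,W)\longrightarrow\prod_{p\in\PP}H^0W(X_p,X_p)\Big).\]
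It vanishes precisely when there is a \emph{compatible lift}: a lift $\xi$ with $\xi_p=\theta_{X_p}$ for all $p\in\PP$.

A \emph{chain of length $n$} is a diagram over $\mathbb A_n=(1\to\dots\to n)$. If $X$ is such a chain and $\PP$ consists of the vertices and the non-trivial paths, we write $\df{X}_\theta$ and speak of the \emph{$n$-fold defect}.
\end{definition}

\subsection{Properties}

\begin{proposition}\label{props}
\begin{enumerate}
\item A morphism of dg bimodules $\mu\colon W\to W'$ sends $\df{X}^\PP_\theta$ to $\df{X}^\PP_{\mu\theta}$. If $\mu$ is a quasi-isomorphism at all pairs $(X_v,X_w)$, then one vanishes if and only if the other does.
\item If $\Phi\colon\A'\to\A$ is a dg functor, then $\df{X}^\PP_{\Phi^*\theta}=\df{\Phi X}^\PP_\theta$.
\item The vanishing of $\df{X}^\PP_\theta$ depends only on the isomorphism class of $X$ as a diagram in $H^0\A$.
\item The $2$-fold defect of $a\colon U\to V$ vanishes if and only if the naturality defect product $\langle[\iota],[a]\rangle_\theta$ of \cite{DM} does.
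\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from the definitions and the five lemma. Part (2) holds because dg functors preserve cones. For (3), an isomorphism of diagrams in $H^0\A$ lifts to an isomorphism in $\D(Q)$. Conjugation by it preserves compatible lifts, since $\theta$ is natural.

For (4), choose cocycles $d_U,d_V,d$ representing $\theta$ at $U$, $V$ and $\Cone(a)$, and choose $x,y$ with $\partial x=d_Va-ad_U$ and $\partial y=d\iota-\iota d_V$. By definition, $\langle[\iota],[a]\rangle_\theta$ is the class of $z=ds-sd_U-ya-\iota x$ modulo
\[\iota\, H^{-1}W(U,V)+H^{-1}W(V,\Cone(a))\,a.\]
The first summand accounts for the choice of $x$. The second is the kernel of composition with $\rho$. So the claim follows from the identity
\[d-(sd_U\rho+\iota d_Vr+\iota x\rho)=z\rho+\partial(yr).\qedhere\]
\end{proof}

\section{Heller's isomorphism}\label{sec:heller}

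We follow the description of Heller's theory in \cite[\S3]{DM}, checking that the part we need does not use split idempotents. Let $\T$ be a pretriangulated category. As usual, we assume that $\Sigma$ is an automorphism.

The category $\Mod\T$ of finitely presented functors is abelian and Frobenius, and its projective objects are the summands of representables; see \cite[\S2.2]{HL}. Let $\Ac(\T)$ be the dg category of complexes over $\T$ which are acyclic in $\Mod\T$. The functor $Z^0\colon H^0\Ac(\T)\to\underline{\Mod}\,\T$ is an equivalence. Every commutative square in degrees $-1,0$ between acyclic complexes extends to a chain map, which is unique up to homotopy.

A complex is \emph{periodic} if $U^{j+3}=\Sigma U^j$ and $d^{j+3}=\Sigma d^j$. We identify triangles whose consecutive composites vanish with periodic complexes, placing the three objects in degrees $-1,0,1$. A graded map $f$ between periodic complexes is \emph{periodic} if $f^{j+3}=\Sigma f^j$. The mapping cone of a morphism of triangles is then the cone of a periodic chain map.

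Consider the dg bimodule $\hom(\Sigma-,-[3])$, where $\Sigma$ acts termwise and $(f[3])^j=(-1)^{|f|}f^{j+3}$. A periodic complex $U$ has a cocycle $\tilde\delta_U$ in it, given by $\tilde\delta_U^j=(-1)^j$. For a graded map $f\colon U\to V$ between periodic complexes, put $\nabla f=\tilde\delta_Vf-f\tilde\delta_U$. Then $\nabla$ commutes with $\partial$, and
\[(\nabla f)^j=(-1)^{j+|f|}(\Sigma f^j-f^{j+3}).\]
Hence $\nabla f=0$ if and only if $f$ is periodic. Solving recursively, we also get:
\begin{equation}\label{solve}
\text{every $x$ of degree $-1$ is $\nabla\zeta$ for some $\zeta$ with $\zeta^{-1}=\zeta^0=\zeta^1=0$.}
\end{equation}
For such a $\zeta$, the components of $\partial\zeta$ in degrees $-1$ and $0$ vanish.

Every acyclic complex $U$ is homotopy equivalent to a distinguished triangle $T$ on $d_U^{-1}$, by a map which is the identity in degrees $-1,0$. We define $\delta_U$ by transporting $[\tilde\delta_T]$. By (TR3), every homotopy class of maps between distinguished triangles has a periodic representative. So $\delta$ is well defined and commutes with morphisms of degree $0$. By (TR2), $T[1]$ is distinguished, and the canonical isomorphism of degree one between $T[1]$ and $T$ is periodic. Thus $\delta$ is an invertible natural class.

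\begin{lemma}\label{recognition}
A periodic acyclic complex $U$ is a distinguished triangle if and only if $\tilde\delta_U$ represents $\delta_U$. In particular, among periodic acyclic complexes, being distinguished is invariant under periodic homotopy equivalences.
\end{lemma}

\begin{proof}
Suppose that $\tilde\delta_U$ represents $\delta_U$, and let $f\colon T\to U$ be as above. By naturality, $\nabla f=\partial x$ for some $x$. Choose $\zeta$ as in \eqref{solve}. Then $f-\partial\zeta$ is periodic and is the identity in degrees $-1,0$. By the five lemma it is an isomorphism. The converse holds by construction, and the last assertion follows by naturality.
\end{proof}

\begin{theorem}[{\cite[Thm.~16.4]{Heller}, in the form given in \cite[\S3]{DM}}]\label{heller}
If idempotents split in $\T$, then every invertible natural class in $\hom(\Sigma-,-[3])$ is the class $\delta$ of a unique pretriangulation of $(\T,\Sigma)$.
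\end{theorem}

We will only use this theorem to construct examples.

\section{The higher octahedral axioms}\label{sec:axioms}

A \emph{$Q$-ladder} in $\T$ consists of a distinguished triangle for each vertex of $Q$ and a commutative square between their first morphisms for each arrow. A \emph{filling} extends each square to a morphism of triangles. It is therefore a $Q$-diagram $X$ in $\Ac(\T)$. We call it \emph{$\PP$-good} if $X_p$ is distinguished for all $p\in\PP$.

\begin{theorem}\label{general}
A $Q$-ladder has a $\PP$-good filling if and only if $\df{X}^\PP_\delta=0$ for some, equivalently any, filling $X$. Every $Q$-ladder has a $\PP$-good filling if and only if $\df{X}^\PP_\delta=0$ for every $Q$-diagram $X$ in $\Ac(\T)$.
\end{theorem}

\begin{proof}
All fillings of a ladder agree in $H^0\Ac(\T)$, and every $Q$-diagram is isomorphic there to a filling of some ladder. By Proposition \ref{props}(3), it is enough to prove the first assertion.

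A filling $X$ has the lift $\xi=[\tilde\delta,0]$. The structure maps of the cones are periodic, so \eqref{xip} gives $\xi_p=[\tilde\delta_{X_p}]$. By Lemma \ref{recognition}, $X$ is $\PP$-good if and only if this lift is compatible.

Conversely, let $[d,x]$ be a compatible lift on a filling $X$. Since the vertices are tests, we may assume that $d_v=\tilde\delta_{X_v}$. Then $\partial x_a=\nabla a=0$. We correct the arrows as in \cite[\S4]{DM}: choose $\zeta_a$ with $\nabla\zeta_a=x_a$ as in \eqref{solve}, and put $a'=a-\partial\zeta_a$. Then $a'$ is periodic and agrees with $a$ in degrees $-1,0$. So the $a'$ form another filling $X'$.

By Remark \ref{derived}, $(1,\zeta)\colon X\to X'$ is an isomorphism in $\D(Q)$, and it carries $[\tilde\delta,x]$ to $[\tilde\delta,x-\nabla\zeta]=[\tilde\delta,0]$. This last lift is therefore compatible, and $X'$ is $\PP$-good.
\end{proof}

\begin{corollary}\label{chains}
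A pretriangulated category satisfies \TR{n} if and only if all $n$-fold defects of $\delta$ vanish.
\end{corollary}

We call $\T$ \emph{algebraic} if it has a fully faithful exact functor to the homotopy category of complexes over an additive category.

\begin{lemma}\label{algebraic}
If $\T$ is algebraic, then all defects $\df{X}^\PP_\delta$ vanish, for all $Q$ and $\PP$.
\end{lemma}

\begin{proof}
Represent the first morphisms of the triangles of a ladder by degreewise split monomorphisms of complexes. By homotopy extension, all squares can be made to commute strictly. Fill the ladder with the induced maps between standard triangles. Then every $X(p)$ is induced by a strictly commutative square $(a,b)$ from some $u\colon U\to V$ to some $u'\colon U'\to V'$.

Such a morphism is well known to be good. Indeed, the cone of the first map of its mapping cone has underlying graded object $V[1]\oplus U'[1]\oplus U[1]\oplus V\oplus V'$. The formula
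\[(y,x',x,y_0,y')\mapsto(-x,\ x'+ax,\ y'+by_0)\]
defines a homotopy equivalence from it to $U[1]\oplus\Cone(u')$, which identifies the mapping cone with a standard triangle. Now apply Theorem \ref{general}.
\end{proof}

We turn to $n=3$. An \emph{octahedron} on $X\xrightarrow{f}Y\xrightarrow{g}Z$ consists of distinguished triangles $(f,f',f'')$, $(g,g',g'')$, $(gf,h',h'')$, with third objects $D,F,E$ respectively, and a distinguished triangle
\[D\xrightarrow{k}E\xrightarrow{k'}F\xrightarrow{\Sigma f'\circ g''}\Sigma D,\]
such that $kf'=h'g$, $h''k=f''$, $k'h'=g'$ and $g''k'=\Sigma f\circ h''$. Put $l=h'g$. The octahedron is \emph{good} \cite[\S2]{CO} if the following triangles are also distinguished:
\begin{gather}
Y\xrightarrow{\;l\;}E\xrightarrow{\binom{-h''}{k'}}\Sigma X\oplus F\xrightarrow{(\Sigma f\ \ g'')}\Sigma Y,\label{mv1}\\
Y\xrightarrow{\binom{-f'}{g}}D\oplus Z\xrightarrow{(k\ \ h')}E\xrightarrow{\Sigma f\circ h''}\Sigma Y.\label{mv2}
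\end{gather}

\begin{proposition}\label{bbd}
A pretriangulated category satisfies \TR{3} if and only if every composable pair has a good octahedron.
\end{proposition}

\begin{proof}
We first change the orientation of the quiver. For cospans $U\xrightarrow{a}V\xleftarrow{b}U'$, take as tests the three vertices, $a$, $b$ and $(a\ b)$. The reflection functor sends a cospan to the chain $U\to V\to\Cone(b)$. It is an equivalence between the derived categories of diagrams, and it commutes with $-\otimes^{\mathbb L}W$. The six test objects of this chain are naturally isomorphic to $U$, $V$, $\Cone(b)$, $\Cone(a)$, $U'[1]$ and $\Cone(a\ b)$. Every chain of length $3$ arises in this way, up to isomorphism. Hence \TR{3} is equivalent to the vanishing of the defects of all cospans.

Given $f$ and $g$, choose distinguished triangles $T_f=(f,f',f'')$ and $(g,g',g'')$. Put $e=-\Sigma^{-1}g''$, so that $T_e=(e,g,g')$ is distinguished. Consider a distinguished triangle
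\[T\colon\quad X\oplus\Sigma^{-1}F\xrightarrow{(f\ e)}Y\xrightarrow{\;l\;}E\xrightarrow{\binom{h''}{k'}}\Sigma X\oplus F.\]
Up to rotation and the sign of $X$, it has the form \eqref{mv1}. The two inclusions and the identity of $Y$ define a ladder $T_f\to T\leftarrow T_e$. Its fillings are the pairs
\[a=\big(\tbinom10,1,k\big),\qquad b=\big(\tbinom01,1,h'\big)\]
such that $kf'=l=h'g$, $h''k=f''$, $k'k=0$, $k'h'=g'$ and $h''h'=0$. Cancelling the identity entries in the differentials gives periodic homotopy equivalences
\[\Cone(a)\simeq(f'e,\,k,\,k'),\qquad\Cone(b)\simeq(gf,\,h',\,h''),\qquad\Cone(a\ b)\simeq\eqref{mv2}.\]
The first of these triangles is the rotation of $(k,k',\Sigma f'\circ g'')$. By Lemma \ref{recognition}, a choice of $T$ together with a good filling is the same thing as a good octahedron. So \TR{3} implies that good octahedra exist, by Theorem \ref{general}.

Conversely, suppose that they exist. Then the defect vanishes on each cospan of the above form. Its image under $Z^0$ is $\im f\to\im f+\im e\leftarrow\im e$. Any two subobjects of a representable functor occur as $\im f$ and $\im e$. It remains to see that every cospan $U\to V\leftarrow U'$ in $\underline{\Mod}\,\T$ is isomorphic to one given by two subobjects and their sum.

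Adding a projective to $U$, we may assume that $U\oplus U'\to V$ is an epimorphism. Embed its kernel $N$ in an injective $I$, and form the pushout $V'$ of the monomorphisms $N\to U\oplus I$ and $N\to U'\oplus I$. The map $V'\to V$ is an epimorphism with kernel $I\oplus I$. Hence $U\oplus I\to V'\leftarrow U'\oplus I$ is stably isomorphic to the given cospan, and it consists of two subobjects whose sum is $V'$. Finally, embed $V'$ in a representable functor.
\end{proof}

\section{Examples}\label{sec:examples}

We first produce natural classes with prescribed defects over path algebras. We then transfer them to acyclic complexes and use them to twist $\delta$.

Modules are right modules, and $\D(B)$ is the derived category of all $B$-modules. We write $(-)^*$ for the $\Bbbk$-dual and $\boxtimes$ for the external tensor product over $\Bbbk$. Tensor products of objects of derived categories are derived.

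\subsection{Natural classes over path algebras}

Let $R$ be the path algebra of $Q$, with the convention that $Q$-diagrams of $B$-modules are $R$-$B$-bimodules. The bimodule $R$ is then the $Q$-diagram of the indecomposable projectives $e_vR$. Let $\mathbb S=-\otimes_RR^*$ be the Serre functor, and put $U^\dagger=\RHom_R(U,R)$. Let $\Ch(R)$ be the dg category of possibly unbounded complexes of finite-dimensional modules.

Put $I_{uv}=Re_u\boxtimes(Re_v)^*$. Every bounded complex $M$ of $R$-bimodules is quasi-isomorphic to a bounded complex of direct sums of the $I_{uv}$. To see this, apply $-\otimes_RR^*$ to a bounded projective resolution of $M\otimes_R(R^*)^{-1}$. For such a model of $M$, the dg $\Ch(R)$-bimodule
\[W_M(U,V)=\hom_R(U,V\otimes_RM)\]
computes $\RHom_R(U,V\otimes_RM)$. The lifts on a diagram $F$ are the morphisms $F\to F\otimes_RM$ in the derived category of diagrams of $R$-modules.

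\begin{proposition}\label{theta}
Let $\omega\colon R\to K$ be a non-zero morphism in $\D^b(\Mod R^e)$. Suppose that, for each indecomposable $Y\in\Mod R$, we have $Y\otimes K\cong\mathbb S^2Y$, $Y\otimes\omega=0$, and $Y\cong R_p$ for some $p\in\PP$. Then there are a bounded complex of bimodules $M$, with $H^jM=0$ for $j<-1$, and a natural class $\theta$ in $W_M$, such that:
\begin{enumerate}
\item $\df{R}^\PP_\theta\neq0$.
\item If $F\otimes\omega=0$ for all bounded chains $F$ of length $n$, then all $n$-fold defects of $\theta$ vanish.
\end{enumerate}
If $R$ is representation-finite, $M$ can be taken finite-dimensional.
\end{proposition}

\begin{proof}
Let $P=\bigoplus_YY^\dagger\boxtimes(Y\otimes K)$, where $Y$ runs over the indecomposables. Let $\beta\colon P\to K$ be given by the evaluation maps, and define $M$ by a triangle
\[M\longrightarrow R\oplus P\xrightarrow{(\omega\ \beta)}K\longrightarrow M[1].\]
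The object $\mathbb S^2Y$ is a module placed in degree $0$, $-1$ or $-2$. Degree $-2$ only occurs if $Y$ is not projective, and then $Y^\dagger$ is concentrated in degree $1$. Hence $P$, $K$ and $M$ are bounded and have no cohomology below degree $-1$.

Each $U\in\Ch(R)$ is, in $\D(R)$, a direct sum of shifts of indecomposables. So $U\otimes\beta$ is a split epimorphism and $U\otimes\omega=0$. Therefore $(1,0)\colon U\to U\oplus(U\otimes P)$ factors uniquely through a morphism $\theta_U\colon U\to U\otimes M$. By uniqueness, $\theta$ is a natural class.

(1) A compatible lift is a morphism $\xi\colon R\to M$ in $\D(R^e)$ with $Y\otimes\xi=\theta_Y$ for all indecomposables $Y$. Let $(\alpha,\gamma)\colon R\to R\oplus P$ be the induced morphism. Then $Y\otimes\alpha=1$ and $Y\otimes\gamma=0$ for all $Y$, so $\alpha=1$. Since $Y^\dagger\cong(\mathbb SY)^*$, we have
\[\Hom_{\D(R^e)}(R,Y^\dagger\boxtimes Z)\cong\Hom_{\D(R)}(\mathbb SY,Z),\]
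by tensoring with $\mathbb SY$ and evaluating. So all components of $\gamma$ vanish. As $R$ is compact in $\D(R^e)$, we get $\gamma=0$. Hence $\omega=\omega\alpha+\beta\gamma=0$, a contradiction.

(2) An arbitrary chain $F$ in $\Ch(R)$ is the union of an increasing sequence of bounded subchains $F_i$. The spaces $\Hom(F_i,F\otimes K[j])$ are finite-dimensional, so
\[\Hom(F,F\otimes K)=\varprojlim\Hom(F_i,F\otimes K).\]
Thus $F\otimes\omega=0$, and $(1,0)\colon F\to F\oplus(F\otimes P)$ factors through some $\xi\colon F\to F\otimes M$. By the uniqueness in the definition of $\theta$, we have $\xi_p=\theta_{F_p}$ for every test $p$.
\end{proof}

The next lemma is the reason why the hierarchy is strict at each level.

\begin{lemma}\label{flags}
Let $Q=\mathbb A_m$ with $m\geq2$. There is a non-zero $\omega\colon R\to K$ in $\D^b(\Mod R^e)$ such that $Y\otimes K\cong\mathbb S^2Y$ for all indecomposables $Y$, and $F\otimes\omega=0$ for all bounded chains $F$ of length $m-1$.
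\end{lemma}

\begin{proof}
Let $\Lambda=\Bbbk[x]/(x^{m+1})$ with $\deg x=1$. Put $S=\Lambda/x^m\Lambda$ and $S_i=x^{m-i}S$. The flag $S_1\subset\dots\subset S_m$ is a section of the Auslander--Reiten quiver of the stable category of finite-dimensional graded $\Lambda$-modules, and $\bigoplus S_i$ is a tilting object with endomorphism algebra $R$. So the dg category of complete resolutions of graded $\Lambda$-modules is quasi-equivalent to that of perfect complexes over $R$; see \cite{Kel}.

Under this equivalence, the degree shift $(m-1)$ becomes $-\otimes K$ for some bimodule complex $K$. Multiplication by $x^{m-1}$ becomes a morphism $\omega\colon R\to K$. The Auslander--Reiten translate is $(-1)$, and $[2]\cong(m+1)$. Hence $(m-1)$ agrees with $\mathbb S^2$ on objects.

Passing to filtered complete resolutions, the bounded derived category of chains of length $n$ is identified with the category of flags $V_1\subseteq\dots\subseteq V_n$ of graded $\Lambda$-modules, modulo flags of free modules; compare \cite{KLM}. The chain $R$ corresponds to $S_\bullet$. We must therefore show that $x^{m-1}$ factors through a flag of free modules on every flag of length $m-1$, but not on $S_\bullet$.

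Up to degree shifts, a flag of free modules is a sum of flags which are $0$ before some step $j$ and $\Lambda$ from that step on. A map from $S_\bullet$ to such a flag kills $S_{j-1}$, so it sends $1\in S$ into $x^j\Lambda$. A map in the other direction has image in $S_j=x^{m-j}S$. The composite sends $1$ into $x^mS=0$. Since $x^{m-1}S\neq0$, it follows that $\omega\neq0$.

Now let $n=m-1$ and let $0=V_0\subseteq V_1\subseteq\dots\subseteq V_n$ be a flag. We adapt the conductor argument of \cite{Wang}. Choose a finitely generated graded free $\Bbbk[x]$-module $L$ mapping onto $V_n$, and let $L_i$ be the preimage of $V_i$. Then $x^{n+2}L_n\subseteq L_0\subseteq\dots\subseteq L_n=L$.

Put $x=z^{n+1}$, $y=z^{n+2}$ and $O=\Bbbk[x,y]\subset\Bbbk[z]$. We regrade so that $\deg z=1$. Since $y^{n+1}=x^{n+2}$,
\[\mathcal M=\bigoplus_{i=0}^nL_i\,y^i\ \subset\ L\otimes_{\Bbbk[x]}\Bbbk[z^{\pm1}]\]
is a graded $O$-module. Its summand $L_iy^i$ consists of the degrees congruent to $i$ modulo $n+1$. The graded $\Bbbk[z]$-module $\Bbbk[z]\mathcal M$ is finitely generated and free, and it is generated by $\mathcal M$. So it has a homogeneous basis $\{b_\alpha\}$ contained in $\mathcal M$. Let $\mathcal M'=\bigoplus Ob_\alpha\subseteq\mathcal M$.

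Every integer $\geq n(n+1)$ is a non-negative combination of $n+1$ and $n+2$. Hence $x^n\Bbbk[z]\subseteq O$, and $x^n\mathcal M\subseteq\mathcal M'$. Writing $\mathcal M'=\bigoplus L_i'y^i$, we obtain $x^nL_i\subseteq L_i'\subseteq L_i$. So $x^n$ factors as
\[V_i=L_i/L_0\longrightarrow L'_i/L'_0\longrightarrow L_i/L_0=V_i.\]
A basis element $b_\alpha=\ell y^j$, with $0\leq j\leq n$, contributes to $L_i'$ the summand $\Bbbk[x]\ell$ if $i\geq j$, and the summand $x^{n+2}\Bbbk[x]\ell$ if $i<j$. Therefore $L'_\bullet/L'_0$ is a flag of free $\Lambda$-modules.
\end{proof}

\begin{lemma}\label{kronecker}
Let $Q$ be the Kronecker quiver and $K=R^*\otimes_RR^*$. There is a non-zero $\omega\colon R\to K$ such that $F\otimes\omega=0$ for all bounded chains $F$, of any length.
\end{lemma}

\begin{proof}
The Serre functor of $\D^b(\Mod R^e)$ sends $R$ to $K$, and $R$ has endomorphism ring $\Bbbk$. By Serre duality there is an $\omega\neq0$ such that $\omega\epsilon=0$ unless $\epsilon$ is a split epimorphism.

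View a chain $F$ as a complex of $\Gamma$-$R$-bimodules, with $\Gamma=\Bbbk\mathbb A_n$. By adjunction, $F\otimes\omega$ corresponds to $\omega\epsilon$, where $\epsilon\colon F^\dagger\otimes_\Gamma F\to R$ is the evaluation. If $\epsilon$ split, each $R$-module would be a summand of an object in the image of $-\otimes_\Gamma F$. This is impossible, because $\Gamma$ is representation-finite and $R$ is not.
\end{proof}

\subsection{Transfer to acyclic complexes}

\begin{proposition}\label{transfer}
Let $M$ be a bounded complex of $R$-bimodules with $H^jM=0$ for $j<-1$, and let $\theta$ be a natural class in $W_M$. There are an algebra $A$, finite-dimensional if $M$ is, and a natural class $\eta$ in the bimodule $\hom(-,-)$ over $\Ac(K^-(\proj A))$, such that:
\begin{enumerate}
\item Each $\eta_U$ is represented by a chain map of square zero.
\item If all $n$-fold defects of $\theta$ vanish, so do those of $\eta$.
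\item If $\df{R}^\PP_\theta\neq0$, then $\df{X}^\PP_\eta\neq0$ for some $Q$-diagram $X$ in $\Ac(K^b(\proj A))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a finite-dimensional algebra $B$ and a bounded complex $N$ of $B$-bimodules, let $[N]$ be the $\D^-(\Mod B)$-bimodule
\[[N](U,V)=\Hom_{\D(B)}(U,V\otimes_BN).\]
A bounded complex $\mathbf E$ of $\D^-(\Mod B)$-bimodules defines a dg bimodule $\overline{\mathbf E}$ over $\Ac(\D^-(\Mod B))$. Its value at $(U,V)$ is the total complex with terms $\prod_i\mathbf E^j(U^i,V^{i+l})$. This construction preserves quasi-isomorphisms. In particular, $\overline{[N]}(U,V)=\hom(U,V\otimes_BN)$, where the tensor product is taken termwise.

\smallskip
\emph{Step 1: the quiver $\mathbb A_2$.} Let $C$ be the algebra whose modules are linear maps $V_1\to V_2$. Let $T$ be the distinguished triangle
\[(0\to\Bbbk)\longrightarrow(\Bbbk=\Bbbk)\longrightarrow(\Bbbk\to0)\longrightarrow(0\to\Bbbk)[1],\]
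viewed as a periodic complex. Every object of $\D(C)$ is a sum of copies of the terms $T^j$. The space $\Hom(T^i,T^j)$ is $\Bbbk$ if $j\in\{i,i+1\}$, and is zero otherwise. Moreover, $C=T^{-1}\oplus T^0$ and $T^j\otimes C^*\cong T^{j+1}$.

Put $\phi(V_1\to V_2)=\im(H^0V_1\to H^0V_2)$, and let $\Phi$ be the dg functor which applies $\phi$ termwise. For acyclic complexes $U,V$ over $\D(C)$, the map
\begin{equation}\label{phi}
\Phi\colon\hom(U,V)\longrightarrow\hom_\Bbbk(\Phi U,\Phi V)
\end{equation}
is a quasi-isomorphism. Indeed, by the above description, every acyclic complex is homotopy equivalent to some $\bigoplus_jZ_j\otimes T[j]$ with $Z_j$ vector spaces. This sum is also a product. Finally, $\Phi T=\Bbbk$, and $\hom(Z\otimes T,Z'\otimes T)$ has cohomology $\Hom_\Bbbk(Z,Z')$, concentrated in degree $0$.

\smallskip
\emph{Step 2: from $R$ to $A_0=R\otimes C$.} The same formula defines a dg functor $\Phi\colon\Ac(\D^-(\Mod A_0))\to\Ch(R)$. Take a model of $M$ whose terms $M^i$ are sums of the $I_{uv}$, concentrated in degrees $[-c,c]$ with $c\geq1$. For a vector space $Z$ and a bounded complex $B$ of $C$-bimodules,
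\begin{equation}\label{elementary}
[(Z\otimes I_{uv})\boxtimes B](U,V)=\Hom_{\D(C)}(Ue_v,\ Z\otimes Ve_u\otimes_CB).
\end{equation}
Let $[M\boxtimes B]$ denote the complex of bimodules with terms $[M^i\boxtimes B]$. By \eqref{phi} and \eqref{elementary}, $\Phi$ induces a quasi-isomorphism
\begin{equation}\label{first}
\overline{[M\boxtimes C]}\xrightarrow{\ \sim\ }\Phi^*W_M.
\end{equation}

Let $X_0$ be the $Q$-diagram formed by the complexes $e_vR\boxtimes T$. It satisfies $\Phi X_0=R$. We call a natural class over $\Ac(\D^-(\Mod A_0))$ \emph{admissible} if its $n$-fold defects all vanish whenever those of $\theta$ do, and its defect at $X_0$ vanishes only if $\df{R}^\PP_\theta$ does. By Proposition \ref{props}, $\overline{[M\boxtimes C]}$ carries an admissible class.

\smallskip
\emph{Step 3: replacing the complex $[M\boxtimes C]$ by a single bimodule.} Let $\Pi$ be the four-dimensional indecomposable projective-injective $C$-bimodule. We have $\rad\Pi\cong C$ and $\Pi/\soc\Pi\cong C^*$, and hence an exact sequence
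\[0\to C\to\Pi\oplus(\rad\Pi/\soc\Pi)\to C^*\to0.\]
Tensoring it with powers of the invertible complex $C^*$ gives triangles $B_j\to J^j\to B_{j+1}\to B_j[1]$ with $B_j\simeq(C^*)^{\otimes j}$. They have three properties.
\begin{itemize}
\item[(a)] They split after tensoring with any object of $\D(C)$, because $\Hom(T^i,T^{i+2})=0$.
\item[(b)] The functor $-\otimes J^j$ sends acyclic complexes to contractible ones. Indeed, $\Pi$ and the two simple summands of $\rad\Pi/\soc\Pi$ are external tensor products, so this functor is a sum of functors that factor through $\D(\Bbbk)$.
\item[(c)] For $j\leq1$, the complex $B_j\simeq T^{j-1}\oplus T^j$ has no cohomology in negative degrees.
\end{itemize}
By descending induction on $j$, realize these triangles for $|j|\leq2c$ by short exact sequences of bounded complexes of finite-dimensional bimodules. Splicing them gives an exact sequence of complexes
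\[J\colon\quad0\to B_{-2c}\to J^{-2c}\to\dots\to J^{2c}\to B_{2c+1}\to0,\]
where $J^j$ is in position $j$.

Let $E=M\boxtimes J$, totalized with respect to the degree of $M$ and the position in $J$. This is a finite exact sequence of complexes of $A_0$-bimodules. Let $N=\ker(E^0\to E^1)$.

By (a) and \eqref{elementary}, each $[M^i\boxtimes J]$ is exact, and hence so is $[E]$. Consider the triangles $Z^j(E)\to E^j\to Z^{j+1}(E)\to$. Induction from the left end shows that $[Z^j(E)]\to[E^j]$ is injective and that its image consists of the cocycles of $[E]$. In particular, $[N]\to[E^{\geq0}]$ is a quasi-isomorphism. So is $[M\boxtimes B_0]\to[M\boxtimes J^{\geq0}]$, by (a). We obtain a zigzag, natural in $M$,
\begin{equation}\label{zigzag}
\overline{[M\boxtimes C]}\cong\overline{[M\boxtimes B_0]}\to\overline{[M\boxtimes J^{\geq0}]}\leftarrow\overline{[E^{\geq c}]}\to\overline{[E^{\geq0}]}\leftarrow\overline{[N]}.
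\end{equation}
The two middle arrows are injective. Their cokernels have finite filtrations with quotients the shifts of $\overline{[M^i\boxtimes J^j]}$ for $-c\leq j<2c$, which are acyclic by (b) and \eqref{elementary}. Thus \eqref{zigzag} consists of quasi-isomorphisms, and $\overline{[N]}$ carries an admissible class.

Now let $M'=\tau_{\geq-1}M$, so that $M\to M'$ is a quasi-isomorphism, and let $N'=Z^0(M'\boxtimes J)$. The complex $N'$ has a finite filtration with quotients $M'^i\boxtimes B_{-i}$ for $i\geq-1$. By (c), it has no cohomology in negative degrees.

For any $R$-bimodule $H$, we have
\[[H\boxtimes B](e_vR\boxtimes U,\ e_wR\boxtimes V)=\Hom_{\D(C)}(U,\ e_wHe_v\otimes V\otimes_CB).\]
Using this formula in place of \eqref{elementary}, we see that the zigzag \eqref{zigzag} for $M'$ consists of quasi-isomorphisms at the pair $(e_vR\boxtimes T,\,e_wR\boxtimes T)$. At this pair, the first term of the zigzag is naturally quasi-isomorphic to $e_wM'e_v$, and similarly for $M$. Hence $\overline{[N]}\to\overline{[N']}$ is a quasi-isomorphism at all pairs of objects of $X_0$. By Proposition \ref{props}(1), $\overline{[N']}$ carries an admissible class $\vartheta$.

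\smallskip
\emph{Step 4: replacing $N'$ by a module.} Represent $N'$ by a complex $G=(G^0\to\dots\to G^t)$ of $A_0$-bimodules. Let $A_1$ be the algebra whose modules are the complexes of $A_0$-modules in degrees $0,\dots,t$. It is the tensor product of $A_0$ with a radical square zero algebra of type $\mathbb A_{t+1}$, so it is finite-dimensional and has finite global dimension.

Let $\res$ be restriction along the projection $A_1\to A_0$ that places a module in degree $0$. Its left adjoint is the exact functor $\pi_1(V)=V^0$, and its derived right adjoint is the total complex. We regard $G$ as an $A_0$-$A_1$-bimodule and, through $A_1\to A_0$, as an $A_1$-bimodule. Then
\[[N'](\pi_1U,\pi_1V)\cong\Hom_{\D(A_1)}(\res\pi_1U,\ \pi_1V\otimes_{A_0}G).\]
Composition with the unit $U\to\res\pi_1U$ gives a morphism of bimodules $\pi_1^*[N']\to[G]$. It is invertible on the image of $\res$.

\smallskip
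\emph{Step 5: a trivial extension.} Let $A=A_1\ltimes G$, and consider the exact functors
\begin{align*}
\pi&=\pi_1(-\otimes_AA_1)\colon K^-(\proj A)\to\D^-(\Mod A_0),\\
\sigma&=\res(-)\otimes_{A_1}A\colon\D^-(\Mod A_0)\to K^-(\proj A).
\end{align*}
They preserve acyclic complexes, $\pi\sigma\cong1$, and $\sigma$ preserves perfect complexes. The inclusion of the ideal $G\subset A$ gives
\[[G](U\otimes_AA_1,V\otimes_AA_1)=\Hom_{\D(A)}(U,V\otimes_AG)\longrightarrow\Hom(U,V).\]
Together with Step 4, this defines a morphism of bimodules $\mu\colon\pi^*[N']\to\Hom$. Its image has square zero, since $G^2=0$ in $A$. Moreover, $A=A_1\oplus G$ as an $A_1$-bimodule. So $\sigma^*\mu$ is the inclusion of the second summand in the natural decomposition
\[\Hom(\sigma U,\sigma V)=\Hom(\res U,\res V)\oplus[N'](U,V).\]

Put $\eta=\mu(\pi^*\vartheta)$. Then (1) is clear, and (2) follows from Proposition \ref{props}. For (3), take $X=\sigma X_0$. The projection onto the second summand sends $\df{X}^\PP_\eta$ to $\df{X_0}^\PP_\vartheta$, which is not zero.
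\end{proof}

\subsection{The twisted pretriangulations}

Let $A$ and $\eta$ be as in Proposition \ref{transfer}. Let $\T$ be $K^b(\proj A)$ or, when $A$ is finite-dimensional, $\D^b(\Mod A)$. Both are full subcategories of $K^-(\proj A)$ with split idempotents. Let $\delta_0$ be the class of the usual triangulation. Since $\eta^2=0$,
\[\delta=\delta_0\circ\Sigma(1+\eta)\]
is an invertible natural class. By Theorem \ref{heller}, it defines a pretriangulation of $\T$. We write $\T^\eta$ for the resulting pretriangulated category. By Lemma \ref{recognition}, $K^b(\proj A)^\eta$ is a pretriangulated subcategory of $\D^b(\Mod A)^\eta$.

\begin{lemma}\label{twist}
For every diagram $X$ in $\Ac(\T)$, the defect $\df{X}^\PP_\delta$ vanishes if and only if $\df{X}^\PP_\eta$ does.
\end{lemma}

\begin{proof}
By Lemma \ref{algebraic}, $\delta_0$ has a compatible lift $\xi_0\colon\Sigma X\to X[3]$. It is invertible by Remark \ref{derived}. Since $(-)_p$ is an additive functor, $\xi\mapsto\xi_0\circ\Sigma(1+\xi)$ is a bijection between the compatible lifts of $\eta$ and those of $\delta$.
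\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) Take $Q=\mathbb A_m$ with the tests that define the $m$-fold defect. Every indecomposable $R$-module is some $R_p$. Apply Proposition \ref{theta} to the morphism of Lemma \ref{flags}, and then Proposition \ref{transfer}. We obtain a finite-dimensional algebra $A$ and a class $\eta$ whose $(m-1)$-fold defects all vanish, and which has a non-zero $m$-fold defect over $K^b(\proj A)$. By Lemma \ref{twist} and Corollary \ref{chains}, $\T^\eta$ satisfies \TR{m-1} but not \TR{m}.

(2) Take the Kronecker quiver and the set $\PP$ of all tests. Since $\Bbbk$ is a prime field, every finite-dimensional module has a projective resolution given by integer matrices, so it is some $R_p$. Proceed as before, using Lemma \ref{kronecker}. The category $K^b(\proj A)^\eta$ satisfies \TR{n} for all $n$, but it has a non-zero defect $\df{X}^\PP_\delta$. By Lemma \ref{algebraic}, it is not algebraic.
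\end{proof}

\section{Realization and weight complex functors}\label{sec:hearts}

The twist changes the distinguished triangles very little.

\begin{lemma}\label{same}
If $(u,v,w)$ is distinguished in $\T$, then $(u,v,w')$ is distinguished in $\T^\eta$ for some $w'$.
\end{lemma}

\begin{proof}
Let $T$ be the given triangle, and let $\nu$ be a chain map representing $\eta_T$ with $\nu^2=0$. Define automorphisms $f^j$ of $T^j$ by $f^{-1}=f^0=f^1=1$ and
\[f^{j+3}\circ(1+\Sigma\nu^j)=\Sigma f^j.\]
Let $T'$ be the complex obtained by transporting the differential of $T$ along $f$. The cocycle $\tilde\delta_T\circ\Sigma(1+\nu)$, which represents $\delta_T$, is carried to the map with components $(-1)^j$. As this is a chain map, $T'$ is periodic. By Lemma \ref{recognition}, it is distinguished in $\T^\eta$. Its first two morphisms are $u$ and $v$.
\end{proof}

It follows that $\T$ and $\T^\eta$ have the same full subcategories closed under shifts and cones, the same t-structures and the same weight structures.

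A \emph{realization functor} for a t-structure with heart $\mathcal H$ is an exact functor from $\D^b(\mathcal H)$ which extends the inclusion of $\mathcal H$. A \emph{strong weight complex functor} for a weight structure with heart $\mathcal H$ is an exact functor to $K(\mathcal H)$ which lifts Bondarko's weak weight complex functor. In particular, it restricts to the inclusion on $\mathcal H$, up to isomorphism.

\begin{corollary}\label{hearts}
Let $A$ and $\eta$ be as in the proof of Theorem \ref{thmB}(1), with $m\geq3$, so that the categories below are triangulated.
\begin{enumerate}
\item The object $A$ is tilting in $K^b(\proj A)^\eta$, but this category is not algebraic. In particular, it is not triangle equivalent to $K^b(\proj A)$.
\item The standard bounded weight structure on $K^b(\proj A)^\eta$ has no strong weight complex functor.
\item The standard bounded t-structure on $\D^b(\Mod A)^\eta$ has no realization functor.
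\end{enumerate}
Parts \textup{(1)} and \textup{(2)} also hold for the category of Theorem \ref{thmB}(2), which satisfies \TR{n} for all $n$.
\end{corollary}

\begin{proof}
The object $A$ has no self-extensions of non-zero degree, and by Lemma \ref{same} it generates $K^b(\proj A)^\eta$ as a thick subcategory. This category has a non-zero defect, so it is not algebraic, by Lemma \ref{algebraic}. This proves (1).

Consider an exact functor from $K^b(\proj A)$, with either triangulation, which is the identity on $\proj A$ and takes values in $K(\proj A)$ or in $\D^b(\Mod A)^\eta$. It is bijective on the groups $\Hom(P,P'[j])$ with $P,P'$ projective, because both sides vanish for $j\neq0$. By the five lemma, it is fully faithful.

A strong weight complex functor would therefore embed $K^b(\proj A)^\eta$ in $K(\proj A)$. A realization functor would restrict to a fully faithful exact functor on $K^b(\proj A)$, whose essential image is $K^b(\proj A)^\eta$ by Lemma \ref{same}. Both conclusions contradict (1).
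\end{proof}

\end{document}
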